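\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\hT}{\widehat{\Theta}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bgl}{\mathrm{bgl}_1}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

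\title{Exotic invertible spectra at all large heights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the exotic part of the Picard group of the $K(n)$-local
category is nonzero for every odd prime $p$ and every height $n\ge p-1$.
The proof carries a cohomology class from each height to the next
by means of Torii's generalized Chern character.
\end{abstract}

\section{Introduction}

Fix a prime $p$. The $K(n)$-local spectra that are invertible under the
smash product form Hopkins' Picard group $\Pic_n$.
Morava $E$-homology, with its action of the extended stabilizer group $G_n$,
maps $\Pic_n$ to an algebraic Picard group, which has been computed by
Barthel, Schlank, Stapleton and Weinstein \cite{BSSW}.
The kernel $\kappa_n$ consists of the \emph{exotic} invertible spectra,
those which $E$-homology cannot tell from the sphere.
Hopkins, Mahowald and Sadofsky \cite{HMS} showed that $\kappa_n=0$ if
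$p-1\nmid n$ and $2p-1>n^2$. Outside this range the first problem is
to decide whether $\kappa_n$ vanishes (cf.\ \cite{CZ} and \cite[\S1]{BBGHPS}).

The group $\kappa_n$ is known to be nonzero for $p=2$ and all $n$, by
Heard, Li and Shi \cite{HLS}, and for $n=p-1$, by Beaudry, Goerss, Hopkins
and Stojanoska \cite{BGHS}. It has been computed at height $2$
\cite{GHMR,BBGHPS}. In each of the nonzero cases $p-1$ divides $n$, so that the
stabilizer group $S_n$ contains an element of order $p$.
We know of no example in the literature in which $S_n$ has no $p$-torsion,
and of none with $p$ odd and $n\ge p$.

We recall how Torii \cite{Torii2} compares adjacent heights.
He constructs a field $L$ with commuting actions of $S_{n+1}$ and $S_n$, over
which the formal groups of the two heights become isomorphic. From it he
obtains an equivariant Chern character from $E_{n+1}$ to a coefficient
extension of $E_n$. We use this idea to propagate a cohomology class upward.
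The Dieudonn\'e module of the Honda formal group has a characteristic class
$q_n\in H^{2p-2}_c(S_n;\overline{\F}_p)$, and a completed Chern character
identifies $v_1q_{n+1}$ with $v_1q_n$. At height $p-1$ this class is
detected on a subgroup of order $p$. We show that it then stays nonzero at all
greater heights, including those at which $S_n$ has no such subgroup.
A $J$-homomorphism turns it into an invertible spectrum. Our result is as follows.

\begin{theoremA}[Theorem~\ref{thm:main}]
Let $p$ be an odd prime and $n\ge p-1$. Then $\kappa_n\neq0$.
More precisely, the first descent invariant
\[ \ev:\kappa_n\longrightarrow H^{2p-1}_c(G_n;\pi_{2p-2}E_n) \]
is a nonzero homomorphism.
\end{theoremA}

Together with \cite{HLS}, this shows that $\kappa_n\ne0$ for every pair
$(n,p)$ with $p\le n+1$. In particular, exotic invertible spectra exist
even when $S_n$ has no $p$-torsion. The first such case covered by the
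theorem is $n=p=3$.

In \S\ref{sec:L} we recall Torii's field and a theorem of Barthel, Mann, Ray,
Schlank, Senger, Weinstein and Zhou \cite{BMR} on the cohomology of its
completion, which is an essential input. In \S\ref{sec:char} we define $q_n$.
In \S\ref{sec:theta} we construct the completed Chern character and compare
$q_{n+1}$ with $q_n$. In \S\ref{sec:nonzero} we prove that $v_1q_n\neq0$.
In \S\ref{sec:pic} we construct the invertible spectra and prove Theorem~A.

\section{The Gross--Torii extension}\label{sec:L}

In this section we fix notation and collect what we need about the field
that links heights $n$ and $n+1$.

From now on $p$ is odd, $n\ge2$ and $k=\overline{\F}_p$.
Let $H_n$ be the Honda formal group, $\mathcal{O}_n$ its endomorphism ring
over $k$, and $\Pi\in\mathcal{O}_n$ the endomorphism $X\mapsto X^p$.
Put $S_n=\mathcal{O}_n^\times$ and
$G_n=S_n\rtimes\mathrm{Gal}(k/\F_p)$. The Frobenius acts on $S_n$ as
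conjugation by $\Pi$. We write $\det:S_n\to\Z_p^\times$ for the reduced norm
and $S_n^1$ for its kernel. Let $E_n$ be the Morava $E$-theory of $(H_n,k)$, so that
\[ \pi_*E_n=W(k)[\![u_1,\dots,u_{n-1}]\!][u^{\pm1}],\qquad |u|=-2, \]
and let $\fm$ be the maximal ideal of $\pi_0E_n$. We set
\[ V_n=(\pi_{2p-2}E_n)/p,\qquad V_{n,r}=V_n/\fm^rV_n . \]
The element $v_1=u_1u^{1-p}$ of $V_n$ is invariant.
A compact $p$-adic analytic group has finite dimensional cohomology in each
degree, for finite dimensional discrete coefficients over $k$. Hence
\begin{equation}\label{eq:limit}
 H^s_c(S_n;V_n)=\varprojlim_r H^s_c(S_n;V_{n,r}).
\end{equation}

Let $F$ be the reduction modulo $(p,u_1,\dots,u_{n-1})$ of the universal
deformation of $H_{n+1}$. It is defined over $k[\![u_n]\!]$, and has height
$n$ over $K=k(\!(u_n)\!)$. Let $L/K$ be generated by the coefficients of an
isomorphism $F\cong H_n$ over a separable closure. Put $\bS=S_{n+1}\times S_n$.

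\begin{theorem}[\cite{Gross}, \cite{Torii1}, \cite{Torii2}]\label{thm:torii}
The extension $L/K$ is Galois with group $S_n$, and $\bS$ acts on
$(F,L)\cong(H_n,L)$. The group $S_{n+1}$ extends its action on
$(F,k[\![u_n]\!])$, and acts on $(H_n,L)$ through the coefficients alone.
The group $S_n$ extends its action on $(H_n,k)$, and acts on $(F,L)$ through
the coefficients alone.
\end{theorem}

Let $\hL$ be the completion of $L$ for the $u_n$-adic valuation.

\begin{theorem}[{\cite[\S1.2, Theorems D and F]{BMR}}]\label{thm:bmr}
The field $\hL\cong k(\!(t^{1/p^\infty})\!)$ is perfect, and $\bS$ acts on it
continuously. The group $H^j_c(S^1_{n+1};\hL)$ is $k$ for $j=0$, is one
dimensional over $k$ for $j=n+1$, and vanishes otherwise.
In degree $n+1$, an element $a\in\Z_p^\times=S_{n+1}/S_{n+1}^1$ acts by
$a^n$ modulo $p$. If $p-1\mid n$, then $S_n$ acts in that degree by the Tate twist
$k(-1)$, that is, by $\det^{-1}$ modulo $p$.
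\end{theorem}

Nothing below changes if either character is replaced by its inverse.
Since $\hL$ is not discrete, we need a remark on topologies.

\begin{lemma}\label{lem:polish}
Let $C^*$ be a complex of Polish abelian groups with continuous differentials.
If $H^j(C^*)$ is countable, then the $j$-coboundaries are open in the
$j$-cocycles, and the differential maps $C^{j-1}$ openly onto them.
\end{lemma}

\begin{proof}
The coboundaries form an analytic subgroup of countable index in the Polish
group of cocycles. They are not meagre by Baire's theorem, and so are open by
Pettis's theorem. A continuous surjective homomorphism of Polish groups is open.
\end{proof}

\begin{proposition}\label{prop:inj}
Let $Q$ be a finite dimensional discrete representation of $S_n$ over $k$.
Then each $H^s_c(\bS;\hL\otimes_kQ)$ is finite dimensional. The natural map
\[ \iota:H^s_c(S_n;Q)\longrightarrow H^s_c(\bS;\hL\otimes_kQ) \]
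is injective in either of the following cases:
\begin{enumerate}
\item[\rm(a)] $p-1\nmid n$;
\item[\rm(b)] $p-1\mid n$, and $H^j_c(S_n;Q\otimes\det^{\pm1})=0$ for both
signs and all $j\le s-n-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D^b$ be the group of continuous $S^1_{n+1}$-equivariant maps
$\bS^{b+1}\to\hL\otimes Q$. It is Polish and has a basis of open subgroups.
The cohomology of $D^*$ is $H^*_c(S^1_{n+1};\hL)\otimes Q$, which is countable.
By Lemma~\ref{lem:polish} this cohomology is discrete, and the differentials
have continuous sections over their images.
So the double complex $C^a_c(\bS/S^1_{n+1};D^b)$ gives a Hochschild--Serre
spectral sequence
\[ E_2^{a,b}=H^a_c\bigl(\Z_p^\times\times S_n;H^b_c(S^1_{n+1};\hL)\otimes Q\bigr)
   \Longrightarrow H^{a+b}_c(\bS;\hL\otimes Q). \]
The finiteness follows. The map $\iota$ is the split injection
$H^s_c(S_n;Q)\to E_2^{s,0}$ followed by the edge map, and the only differential that can
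hit $E_2^{s,0}$ starts at $E_2^{s-n-2,\,n+1}$. In case (a) this group vanishes,
because $\mu_{p-1}\subset\Z_p^\times$ acts on its coefficients by a nontrivial
character. In case (b) it vanishes by the K\"unneth formula.
\end{proof}

\section{Characteristic classes of Dieudonn\'e modules}\label{sec:char}

In this section we attach a class of degree $2p-3$ to a semilinear
representation over the Witt vectors of length two. It is a secondary class in the
manner of Chern and Simons. The role of the curvature is played by the
obstruction to lifting from $R$ to $W_2(R)$, which is the class $e_1$ of
Friedlander and Suslin \cite{FS}.

Let $R$ be a perfect $\F_p$-algebra. For $g\in GL_m(R)$ let $[g]$ be the
matrix of Teichm\"uller lifts of its entries. If $\gamma\in GL_m(W_2(R))$
reduces to $g$, and $h\in GL_m(R)$, define $\theta(\gamma)$ and $e(g,h)$ in
$M_m(R)$ by
\[ \gamma=(1+p\,\theta(\gamma))[g],\qquad [g][h]=(1-p\,e(g,h))[gh]. \]
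We regard $\theta$ and $e$ as cochains with values in the adjoint
representation. Then $d\theta=e$, and $e$ is a cocycle on $GL_m$.
Both are \emph{algebraic}, by which we mean regular functions on the
perfections of the relevant schemes over $\F_p$.

We use the following consequence of Kempf's vanishing theorem
\cite[II.4.11]{Jantzen}, which passes to perfections by taking a colimit:
\begin{equation}\label{eq:kempf}
\parbox{0.8\textwidth}{every algebraic scalar cocycle of positive degree on a
product of general linear groups, or on a Borel subgroup, is an algebraic coboundary.}
\end{equation}
Form cup products using matrix multiplication. By \eqref{eq:kempf} we have
$\tr(e^{p-1})=db$ for an algebraic cochain $b$ on $GL_m$, unique up to a
coboundary. Hence
\[ x=\tr(\theta e^{p-2})-b \]
is an algebraic cocycle of degree $2p-3$ on $GL_m(W_2)$.

Suppose that a group $\Gamma$ acts on $R$, and acts semilinearly on a free
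$W_2(R)$-module $M$ of rank $m$. A basis gives a $1$-cocycle
$\rho:\Gamma\to GL_m(W_2(R))$. We define $x(M)\in H^{2p-3}(\Gamma;R)$ to be the class of
\[ (g_1,g_2,g_3,\dots)\longmapsto
   x\bigl(\rho(g_1),{}^{g_1}\rho(g_2),{}^{g_1g_2}\rho(g_3),\dots\bigr). \]
A change of basis changes the underlying simplicial map by a homotopy. So
$x(M)$ is well defined, and it is natural in $(\Gamma,R)$. If $\Gamma$ is
profinite, $R$ is a perfect subring of $\hL$, and $\rho$ and the action are continuous,
then the same formula defines a continuous class.
We write $\beta$ for the connecting map of $0\to R\to W_2(R)\to R\to0$.
For trivial actions on $R\subset k$ it is the $R$-linear extension of the usual Bockstein.

\begin{lemma}\label{lem:props}
\begin{enumerate}
\item[\rm(1)] We have $x(M\oplus M')=x(M)+x(M')$, and $x(M)=0$ if $M$ has rank one.
\item[\rm(2)] Let $Z=1+p\Z_p$ act trivially on $R$ and by scalars on $M$. Then
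the class $x(M)$ for $\Gamma\times Z$ is pulled back from $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On block diagonal matrices $\theta$ and $e$ are block diagonal. The
difference between $b$ and the sum of the cochains $b$ of the two blocks is
therefore a cocycle, and \eqref{eq:kempf} applies. In rank one $e=0$, so we may take $b=0$.

(2) Write $z\equiv1+p\,y(z)$ modulo $p^2$. Multiplying by $z$ adds the scalar
$y(z)$ to $\theta$ and does not change $e$ or $b$. Thus $x$ changes by
$y\cup\tr(e^{p-2})$, which is a coboundary by \eqref{eq:kempf}.
\end{proof}

\begin{lemma}\label{lem:cyclic}
Let $\zeta$ be a primitive $p$th root of unity, and let $C_p=\langle\zeta\rangle$ act on
$M=\Z_p[\zeta]/p^2$ by multiplication. Then $\beta x(M)\neq0$ in $H^{2p-2}(C_p;\F_p)$.
\end{lemma}

\begin{proof}
Put $m=p-1$ and use the basis $(\zeta-1)^{m-1},\dots,\zeta-1,1$.
Modulo $p$ the matrix $\rho(\zeta)$ is a unipotent upper triangular Jordan
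block, and the $(m,1)$ entry of $\rho(\zeta)$ is $-p$.

On upper triangular matrices $e$ takes strictly upper triangular values.
So $\tr(e^{p-1})$ vanishes there, and $b$ restricts to a coboundary by
\eqref{eq:kempf}. Moreover $e^{m-1}$ has only a $(1,m)$ entry. Hence $x(M)$ is
represented by
\[ \theta_{m,1}\cup e_{1,2}\cup e_{2,3}\cup\dots\cup e_{m-1,m}. \]
Here $\theta_{m,1}$ is a homomorphism $C_p\to\F_p$ with value $-1$ at $\zeta$.
Let $a$ be the homomorphism with $a(\zeta)=1$. It is each of the superdiagonal entries of
$\rho$ modulo $p$, so
\[ e_{j,j+1}(g,h)=\bigl([a(gh)]-[a(g)]-[a(h)]\bigr)/p \]
represents $\pm\beta a$. Thus $x(M)=\pm a(\beta a)^{p-2}$ and
$\beta x(M)=\pm(\beta a)^{p-1}$.
\end{proof}

Let $M_n$ be the covariant crystalline Dieudonn\'e module of $H_n$ over
$\F_{p^n}$. It is free of rank $n$ over $W(\F_{p^n})$, and $\mathcal{O}_n$ acts
on it linearly. We define
\[ x_n=x(M_n/p^2)\in H^{2p-3}_c(S_n;k),\qquad q_n=\beta x_n\in H^{2p-2}_c(S_n;k). \]
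By Lemma~\ref{lem:props}(1), $x_n$ is pulled back from a class in
$H^{2p-3}(GL(W_2(\F_{p^n}));\F_{p^n})$, where $GL$ is the infinite general linear group.

\section{The completed Chern character $\hT$}\label{sec:theta}

In this section we construct a form of Torii's Chern character with
coefficients in $\hL$, and show that it takes $v_1q_{n+1}$ to $v_1q_n$.
A map of this kind is constructed for ring spectra in \cite[\S1.3]{BMR}.
We need it only on coefficients modulo $p$, and give a direct construction.

Let $R=(\pi_0E_{n+1})/p=k[\![u_1,\dots,u_n]\!]$, and let $\cG$ be the
$p$-divisible group of the universal deformation over $R$. Consider the
equivariant map $R\to k[\![u_n]\!]\subset\hL$. Since $\hL$ is perfect, the
connected--\'etale sequence splits canonically. Theorem~\ref{thm:torii} then gives an
$\bS$-equivariant isomorphism
\begin{equation}\label{eq:split}
 \cG_{\hL}\cong H_n[p^\infty]_{\hL}\times\cG^{\mathrm{et}},
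\end{equation}
where $\cG^{\mathrm{et}}$ is \'etale of height one.

\begin{lemma}\label{lem:versal}
Let $\Lambda$ be an Artinian local $k$-algebra with residue field $\hL$.
Every deformation of $\cG_{\hL}$ to $\Lambda$ is uniquely isomorphic to
$\psi^*\cG$, for a unique $k$-algebra map $\psi:R\to\Lambda$ lifting $R\to\hL$.
\end{lemma}

\begin{proof}
The $u_i$ form a $p$-basis of $R$. So $R$ is formally smooth over $k$, and
$\Omega_{R/k}$ is free on the $du_i$. Along a small extension with kernel $I$,
the lifts of a ring map form a torsor under $\mathrm{Der}_k(R,I)$. The lifts
of the corresponding $p$-divisible group form a torsor under
$\Lie\cG\otimes_R\Lie\cG^\vee\otimes_RI$ \cite[\S4]{Illusie}.
Pullback is equivariant for the Kodaira--Spencer map
$\mathrm{Der}_k(R,R)\to\Lie\cG\otimes_R\Lie\cG^\vee$.
This is a map of free modules of rank $n$. It is an isomorphism at the closed
point by universality, and hence an isomorphism. Now induct on the length of
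$\Lambda$. The isomorphism of deformations is unique by rigidity \cite[Lemma~1.1.3]{Katz}.
\end{proof}

\begin{proposition}\label{prop:theta}
For every $r\ge1$ there is a continuous $\bS$-equivariant $k$-linear map
\[ \hT:V_{n+1}\longrightarrow\hL\otimes_kV_{n,r} \]
with $\hT(v_1)=1\otimes v_1$. Here $\bS$ acts on the source through $S_{n+1}$
and on the target diagonally.
\end{proposition}

\begin{proof}
Let $\Lambda=\hL\otimes_k\pi_0E_n/(p,\fm^r)$. Let $\cG'$ be the product, over
$\Lambda$, of the universal deformation of $H_n[p^\infty]$ and the constant
deformation of $\cG^{\mathrm{et}}$. By \eqref{eq:split} it is a deformation of
$\cG_{\hL}$, and the action of $\bS$ lifts to $(\cG',\Lambda)$.
Lemma~\ref{lem:versal} gives $\psi:R\to\Lambda$ and an isomorphism
$\psi^*\cG\cong\cG'$. Both are equivariant, by uniqueness.
For large $N$ the map $\psi$ agrees with $R\to\hL\subset\Lambda$ on the subring
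$R^{p^N}$, over which $R$ is finite free. So $\psi$ is continuous.

On identity components we obtain an isomorphism of formal groups over $\Lambda$.
The modules $V_{n+1}$ and $V_n$ are the $(p-1)$st tensor powers of the modules of
invariant differentials, and we let $\hT$ be the induced map. It preserves
$v_1$, since this is the Hasse invariant.
\end{proof}

\begin{proposition}\label{prop:compare}
The classes $q_{n+1}$ and $q_n$ have the same image in $H^{2p-2}_c(\bS;\hL)$.
\end{proposition}

\begin{proof}
By naturality of $\beta$ it is enough to compare $x_{n+1}$ and $x_n$.
Restrict $\cG$ to $k[\![u_n]\!]$, and let $\mathbb{M}$ be the value of its
covariant Dieudonn\'e crystal \cite{BBM} on the divided power thickening
$W_2(k[\![u_n]\!])$. This is a free module of rank $n+1$ with a semilinear
action of $S_{n+1}$.

The action is continuous. Indeed, given $r$ there is $N$ such that every
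element of $p^N\mathcal{O}_{n+1}$ lifts to an endomorphism of $\cG$ over
$k[u_n]/u_n^r$ \cite[Lemma~1.1.3]{Katz}. Then $1+p^{N+2}\mathcal{O}_{n+1}$ acts
trivially on this ring and on the base change of $\mathbb{M}$ to $W_2(k[u_n]/u_n^r)$.

Let $O\subset\hL$ be the closure of the perfection of $k[\![u_n]\!]$. We have an
equivariant decomposition $O=k\oplus\fm_O$, where $\fm_O$ is the maximal ideal.
The base change of $\mathbb{M}$ to $W_2(k)$ is that of $M_{n+1}$. Therefore
\[ x(\mathbb{M}\otimes W_2(O))=x_{n+1}+[c] \]
for a continuous cocycle $c$ with values in $\fm_O$.
On the other hand, \eqref{eq:split} shows that $\mathbb{M}\otimes W_2(\hL)$ is
equivariantly the sum of $M_n\otimes W_2(\hL)$ and a module of rank one.
Lemma~\ref{lem:props}(1) now gives
\[ x_n-x_{n+1}=[c]\quad\text{in }H^{2p-3}_c(\bS;\hL). \]

The left side is represented by a cocycle with values in a finite field
$\F_{p^N}$. Applying Frobenius, we see that it is also represented by
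$c^{p^{Nj}}$ for every $j$. By compactness of $\bS$ these cocycles tend uniformly to zero.
The coboundaries are open by Proposition~\ref{prop:inj} and
Lemma~\ref{lem:polish}, so $c^{p^{Nj}}$ is a coboundary for large $j$.
\end{proof}

\begin{corollary}\label{cor:compare}
For every $r$ we have $\hT(v_1q_{n+1})=\iota(v_1q_n)$ in
$H^{2p-2}_c(\bS;\hL\otimes V_{n,r})$.
\end{corollary}

\begin{proof}
Multiply the equality of Proposition~\ref{prop:compare} by the invariant
element $\hT(v_1)=1\otimes v_1$.
\end{proof}

\section{The cohomology group $H^{2p-2}_c(S_n;V_n)$}\label{sec:nonzero}

In this section we show by induction that $v_1q_n\neq0$ for all $n\ge p-1$.
The delicate step goes from height $p-1$ to height $p$, where the $p$-torsion
of the stabilizer group disappears. We prepare for it with two lemmas.

\begin{lemma}\label{lem:base}
For $n=p-1$ the image of $v_1q_n$ in $H^{2p-2}_c(S_n;V_{n,2})$ is nonzero.
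\end{lemma}

\begin{proof}
Since $\mathbb{Q}_p(\zeta)$ has degree $n$, there is an embedding
$\Z_p[\zeta]\subset\mathcal{O}_n$. The module $M_n$ is torsion free over the discrete
valuation ring $W(\F_{p^n})[\zeta]$, and so is free of rank one. By
Lemma~\ref{lem:cyclic}, $q_n$ restricts to a generator of $H^{2p-2}(C_p;k)$.

The group $H^{2p-2}(C_p;V_{n,2})$ is the quotient of the invariants by the image of the
norm $(\zeta-1)^{p-1}$, and the restriction of $v_1q_n$ corresponds to a nonzero
multiple of $v_1$. The space $V_{n,2}$ has dimension $p-1$, with basis
\begin{equation}\label{eq:basis}
 u^{1-p},\quad v_1=u_1u^{1-p},\quad\dots,\quad u_{n-1}u^{1-p}.
\end{equation}
So the $(p-1)$st power of the nilpotent operator $\zeta-1$ vanishes on it,
and the class of $v_1$ is nonzero.
\end{proof}

\begin{lemma}\label{lem:weights}
For $n=p-1$ and $j\le p-3$ we have $H^j_c(S_n;V_{n,2}\otimes\det^{\pm1})=0$.
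\end{lemma}

\begin{proof}
Put $P_i=1+\Pi^i\mathcal{O}_n$, so that $S_n=P_1\rtimes\F_{p^n}^\times$.
Call a character of $\F_{p^n}^\times$ a \emph{root} if it has the form
$t\mapsto t^{p^a-p^b}$. We allow $a=b$.

The element $t$ acts on $P_i/P_{i+1}\cong\F_{p^n}$ as multiplication by
$t^{1-p^i}$. So $H^*(P_i/P_{i+1};k)$ is generated by classes of degrees $1$ and
$2$ on which $\F_{p^n}^\times$ acts by roots. Apply the spectral sequences of the central
extensions $P_1/P_{i+1}\to P_1/P_i$ and pass to the colimit. We find that every
character occurring in $H^j_c(P_1;k)$ is a product of $j$ roots.
The composition factors of $V_{n,2}$ are trivial on $P_1$, and by \eqref{eq:basis} they
are roots too. Thus, if the group in question is nonzero, then $\det^{\epsilon}$ is a
product of $p-2$ roots for some $\epsilon=\pm1$.

Since $\det(t)=t^{1+p+\dots+p^{n-1}}$, we then have integers $c_0,\dots,c_{n-1}$ with
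\[ \sum_a c_a=0,\qquad |c_a|\le p-2,\qquad
   \sum_a(c_a-\epsilon)p^a\equiv0\pmod{p^n-1}. \]
Put $d_a=c_a-\epsilon$. Then $|d_a|\le p-1$ and $\sum d_a=-\epsilon n$. In particular the
$d_a$ are not all equal to $p-1$, and not all equal to $1-p$. Hence
$|\sum d_ap^a|<p^n-1$, and this sum is zero. As $|d_a|<p$, all $d_a$ vanish.
This contradicts $\sum d_a=-\epsilon n$.
\end{proof}

\begin{theorem}\label{thm:v1q}
For every $n\ge p-1$ the class $v_1q_n\in H^{2p-2}_c(S_n;V_n)$ is nonzero.
\end{theorem}

\begin{proof}
The case $n=p-1$ follows from Lemma~\ref{lem:base}. Suppose the statement holds for $n$.
By Corollary~\ref{cor:compare} it is enough to find $r$ such that
$\iota(v_1q_n)\ne0$ with coefficients in $\hL\otimes V_{n,r}$.
We apply Proposition~\ref{prop:inj} with $s=2p-2$.

If $n=p-1$, take $r=2$. The class is nonzero with coefficients in $V_{n,2}$ by
Lemma~\ref{lem:base}. We have $s-n-2=p-3$, so case (b) holds by Lemma~\ref{lem:weights}.

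If $n\ge p$, use \eqref{eq:limit} to choose $r$ such that the class is nonzero with
coefficients in $V_{n,r}$. If $p-1\nmid n$, case (a) holds. Otherwise $n\ge 2p-2$,
so $s-n-2<0$ and case (b) holds trivially.
\end{proof}

Let $\delta$ be the connecting map of
$0\to\pi_{2p-2}E_n\xrightarrow{p}\pi_{2p-2}E_n\to V_n\to0$.
Put $\alpha_1=\delta(v_1)$, and let $\bar\alpha_1\in H^1_c(S_n;V_n)$ be its reduction.

\begin{corollary}\label{cor:alpha}
For every $n\ge p-1$ the class $\bar\alpha_1q_n\in H^{2p-1}_c(S_n;V_n)$ is nonzero.
\end{corollary}

\begin{proof}
Let $Z=1+p\Z_p$ be the central subgroup, and $\mu:S_n\times Z\to S_n$ the multiplication.
An element $z\in Z$ acts on $\pi_{2p-2}E_n$ by $z^{\pm(p-1)}$, the sign depending on
conventions. So it acts trivially on $V_n$, and
\[ H^*_c(S_n\times Z;V_n)=H^*_c(S_n;V_n)\oplus y\cdot H^*_c(S_n;V_n), \]
where $y$ generates $H^1_c(Z;\F_p)$. The cocycle $\bar\alpha_1$ takes $z$ to
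$p^{-1}(z^{\pm(p-1)}-1)v_1$. Hence $\mu^*\bar\alpha_1=\bar\alpha_1+c\,yv_1$ with
$c\in\F_p^\times$. By Lemma~\ref{lem:props}(2) we have $\mu^*q_n=q_n$. Therefore
\[ \mu^*(\bar\alpha_1q_n)=\bar\alpha_1q_n+c\,y\,v_1q_n, \]
and this is nonzero by Theorem~\ref{thm:v1q}.
\end{proof}

\section{Construction of exotic invertible spectra}\label{sec:pic}

In this section we prove the main theorem.

\begin{theorem}[Theorem A]\label{thm:main}
Let $p$ be an odd prime and $n\ge p-1$. Then the homomorphism
$\ev:\kappa_n\to H^{2p-1}_c(G_n;\pi_{2p-2}E_n)$ is nonzero. In particular $\kappa_n\ne0$.
\end{theorem}

We first define $\ev$ by descent for Picard spectra (cf.\ \cite{MS},
\cite[\S1.3]{CZ}). Let $\cE^\bullet$ be the $K(n)$-local Amitsur complex of $E_n$,
with $\cE^s=L_{K(n)}E_n^{\wedge(s+1)}$. Its homotopy groups form the complex of
continuous cochains $C^\bullet_c(G_n;\pi_*E_n)$ \cite{DH}. The $K(n)$-local
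category is the totalization of the categories of $K(n)$-local $\cE^s$-modules
\cite[Propositions 3.22 and 10.10]{Mathew}. These facts pass from finite residue
fields to $k$ by Galois extension.

For a commutative ring spectrum $A$ write $\bgl A=\Sigma\,\mathrm{gl}_1A$. By descent,
$\pi_0\Tot\bgl\cE^\bullet$ is the subgroup of $\Pic_n$ on which $E_n$-homology is
even. The group $\kappa_n$ is the kernel of its map to $H^1_c(G_n;(\pi_0E_n)^\times)$.
Put $\cP^\bullet=\tau_{\ge2p-2}\,\bgl\cE^\bullet$.

\begin{lemma}\label{lem:kappa}
There is an isomorphism $\pi_0\Tot\cP^\bullet\cong\kappa_n$.
\end{lemma}

\begin{proof}
The action of the central subgroup $\mu_{p-1}$ shows that
$H^*_c(G_n;\pi_tE_n)=0$ for $0<t<2p-2$. Hence
$T=\Tot\tau_{\le2p-3}\,\bgl\cE^\bullet$ has
\[ \pi_0T=H^1_c(G_n;(\pi_0E_n)^\times),\qquad
   \pi_1T=H^0_c(G_n;(\pi_0E_n)^\times)=\Z_p^\times, \]
the last equality by \cite[Lemma~1.33]{BG}. Every element of $\pi_1T$ comes from a
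unit of the $p$-complete sphere, and so lifts to $\pi_1\Tot\bgl\cE^\bullet$.
The long exact sequence of $\Tot\cP^\bullet\to\Tot\bgl\cE^\bullet\to T$ gives the lemma.
\end{proof}

The lowest homotopy of $\cP^\bullet$ is
$\pi_{2p-1}\cP^\bullet=C^\bullet_c(G_n;\pi_{2p-2}E_n)$. We let $\ev$ be the map
induced by $\cP^\bullet\to\tau_{\le2p-1}\cP^\bullet$.

Next we construct elements of $\kappa_n$. The construction is a version of the
$J$-construction of \cite{BBGHPS}, with classes in continuous connective $K$-theory
in place of representations of finite quotients of $G_n$.
For a spectrum $Y$ and a profinite set $T=\varprojlim T_i$, let $C(T,Y)$ be the
$p$-completion of $\colim_iY^{T_i}$. For a profinite group $G$ with nerve $G^\bullet$ put
\[ Y^j(BG)=\pi_{-j}\Tot C(G^\bullet,Y). \]

Let $\one$ be the $p$-complete sphere. The ring $\colim_i\one^{T_i}$ is
ind-\'etale over $\one$, so its spaces of maps to commutative $\one$-algebras are discrete and
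determined by $\pi_0$. The inclusion of the locally constant $\Z_p$-valued cochains in
$\pi_0\cE^\bullet$ therefore lifts uniquely to a map of cosimplicial commutative ring
spectra. The functor $\bgl$ preserves finite products and filtered colimits, and the
higher homotopy groups of $\one$ are finite $p$-groups. So we obtain a map
\begin{equation}\label{eq:unit}
 C(G_n^\bullet,\tau_{\ge2p-2}\,\bgl\one)\longrightarrow\cP^\bullet .
\end{equation}
The complex $J$-homomorphism gives a map of spectra
$\Sigma^{2p-2}ku\simeq\tau_{\ge2p-2}ku\to\tau_{\ge2p-2}\,\bgl\one$, which in degree
$2p-2$ is onto $\pi_{2p-3}\one=\Z/p$. Composing it with \eqref{eq:unit} gives a homomorphism
\[ J:ku^{2p-2}(BG_n)\longrightarrow\kappa_n . \]
For $\xi\in ku^{2p-2}(BG_n)$ let $\bar\xi$ be its image in $H^{2p-2}_c(S_n;\F_p)$.

\begin{proposition}\label{prop:J}
The image of $\ev J(\xi)$ in $H^{2p-1}_c(S_n;V_n)$ is a unit multiple of $\bar\alpha_1\bar\xi$.
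\end{proposition}

\begin{proof}
Apply $\tau_{\le2p-1}$ to \eqref{eq:unit}. Since $\pi_{2p-2}\one=0$, we obtain a map
$f:Y\to Y'$ of cosimplicial Eilenberg--Mac Lane spectra, with
\[ \pi_{2p-2}Y=C_c^\bullet(G_n;\F_p),\qquad
   \pi_{2p-1}Y'=C^\bullet_c(G_n;\pi_{2p-2}E_n). \]
The boundary map $Y/p\to\Sigma Y$ restricts to an equivalence on
$\tau_{\ge2p-1}(Y/p)$. So $\Sigma f$ is the composite
\[ \Sigma Y\simeq\tau_{\ge2p-1}(Y/p)\longrightarrow Y'/p\longrightarrow\Sigma Y'. \]
The last map induces $\pm\delta$. The map before it goes between cosimplicial
Eilenberg--Mac Lane spectra of the same degree, and so is determined by its effect on $\pi_{2p-1}$.

For a commutative ring spectrum $A$ there is a natural isomorphism
\[ \pi_{2p-1}((\bgl A)/p)\cong\pi_{2p-2}(A/p), \]
because both groups are computed by maps from a Moore space to a component of
$\Omega^\infty A$. A generator of $\pi_{2p-2}(\one/p)=\Z/p$ maps to a unit multiple of
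$v_1\in V_n$. So the effect on $\pi_{2p-1}$ is multiplication by $v_1$, up to a unit.

Let $\xi_0\in H^{2p-2}_c(G_n;\Z_p)$ be the image of $\xi$. We have shown that, up to a unit,
$\ev J(\xi)=\delta(v_1\xi_0)=\alpha_1\xi_0$. Now reduce modulo $p$ and restrict to $S_n$.
\end{proof}

It remains to lift $q_n$ to connective $K$-theory and to extend the lift to $G_n$.
Put $A=W(\F_{p^n})$ and $Z_m=\tau_{\le2m}(ku/p^m)$ for $m\ge1$. The $Z_m$ form a
tower over $H\F_p$, and each has finitely many nonzero homotopy groups, all finite $p$-groups.

\begin{lemma}\label{lem:ktheory}
Let $y\in H^{2p-3}(GL(A/p^2);\F_p)$ and $m\ge1$. For large $r$, the pullback of
$\beta y$ to $GL(A/p^r)$ lifts to $Z_m^{2p-2}(BGL(A/p^r))$.
\end{lemma}

\begin{proof}
Let $F\Psi$ be the fibre of $\psi^\ell-1$ on $BU$, where the prime $\ell$
topologically generates $\Z_p^\times$. B\"okstedt and Madsen \cite{BM} show that, after
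$p$-completion,
\[ BGL(A)^+\simeq F\Psi\times B(\Z\times F\Psi)\times SU\times U^{n-1}. \]
The space $F\Psi$ is $p$-adically $(2p-4)$-connected, and the second factor has the
mod $p$ cohomology of a circle through degree $2p-3$. So every class of degree $2p-3$ is the sum of a
class from $F\Psi$ and a class with zero Bockstein. The group $H^{2p-2}(F\Psi;\F_p)$ is
spanned by the Chern class $c_{p-1}$ \cite{Quillen1}, and Chern classes lift to $ku$.
Hence the pullback of $\beta y$ to $GL(A)$ lifts to $Z_m^{2p-2}(BGL(A))$.

The $p$-completion of $BGL(A)^+$ is the homotopy limit of the $p$-completions of the
$BGL(A/p^r)^+$ \cite{Panin}, \cite[Theorem~C]{HM}. The latter are infinite loop spaces with finite
homotopy groups, and the homotopy groups of the limit are finitely generated over $\Z_p$.
Induction on Postnikov towers therefore gives
\[ \colim_rH^*(GL(A/p^r);\F_p)\cong H^*(GL(A);\F_p), \]
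and so the same holds for $Z_m$-cohomology. The lemma follows from these two isomorphisms.
\end{proof}

Let $\rho:S_n\to GL_n(A)$ be the representation on $M_n$.

\begin{proposition}\label{prop:lift}
For every $y\in H^{2p-3}(GL(A/p^2);\F_p)$ there is $\xi\in ku^{2p-2}(BG_n)$ with
$\bar\xi=\beta\rho^*y$.
\end{proposition}

\begin{proof}
Fix $m$, and choose $r$ and a lift as in Lemma~\ref{lem:ktheory}. Modulo $p^r$ the
representation $\rho$ factors through a finite quotient of $S_n$. So the lift pulls back to a class
$\xi_m\in Z_m^{2p-2}(BS_n)$.

We claim that $\xi_m$ is invariant under conjugation by $\Pi$.
The conjugate of $M_n$ is the sublattice $\Pi M_n$. The quotient $M_n/\Pi M_n$ is one
dimensional over $\F_{p^n}$, so it is the reduction of a lattice $\Lambda$ of rank
one on which $S_n$ acts by a Teichm\"uller character. Let $N$ be the fibre product of $M_n$
and $\Lambda$ over this quotient. There are exact sequences of $S_n$-lattices
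\[ 0\to\Pi M_n\to N\to\Lambda\to0,\qquad 0\to p\Lambda\to N\to M_n\to0, \]
and they stay exact modulo $p^r$. The map from a classifying space to $BGL(A/p^r)^+$
defined by a representation is additive in exact sequences \cite{Quillen2}.
Since $p\Lambda\cong\Lambda$, the lattices $M_n$ and $\Pi M_n$ define homotopic maps on the
classifying space of a sufficiently large finite quotient of $S_n$. This proves the claim.

The quotient $G_n/S_n=\widehat{\Z}$ has cohomological dimension one. By the
Hochschild--Serre spectral sequence, the invariant class $\xi_m$ extends to
$Z_m^{2p-2}(BG_n)$. Let $T_m\subset Z_m^{2p-2}(BG_n)$ be the set of classes that map to
$\beta\rho^*y$. We have just seen that $T_m$ is nonempty. It is finite, because each
$H^j_c(G_n;\F_p)$ is finite. Hence $\varprojlim T_m\neq\emptyset$.
Finally $C(T,ku)\simeq\varprojlim C(T,Z_m)$ for every profinite set $T$, so
$ku^{2p-2}(BG_n)$ maps onto $\varprojlim Z_m^{2p-2}(BG_n)$.
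\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As noted at the end of \S\ref{sec:char}, we can write $x_n=\sum_ia_i\,\rho^*y_i$ with
$a_i\in\F_{p^n}$ and $y_i\in H^{2p-3}(GL(A/p^2);\F_p)$. Then
$q_n=\sum_ia_i\,\beta\rho^*y_i$. By Corollary~\ref{cor:alpha} there is an index $i$ with
$\bar\alpha_1\cdot\beta\rho^*y_i\ne0$. Proposition~\ref{prop:lift} gives
$\xi\in ku^{2p-2}(BG_n)$ with $\bar\xi=\beta\rho^*y_i$. By Proposition~\ref{prop:J},
the element $J(\xi)\in\kappa_n$ satisfies $\ev J(\xi)\neq0$.
\end{proof}

\begin{corollary}
For every prime $p$ and every $n\ge p-1$, there is an invertible $K(n)$-local
spectrum that has the Morava module of the sphere but is not equivalent to $L_{K(n)}S^0$.
\end{corollary}

\begin{proof}
For odd $p$ this is Theorem~\ref{thm:main}. For $p=2$ it is due to \cite{HLS}.
\end{proof}

\begin{remark}
The induction is carried out on $v_1q_n$ rather than on $\bar\alpha_1q_n$ in order to
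save one degree. For the latter class the step from $p-1$ to $p$ would need vanishing in
degree $p-2$, which is just outside the range of Lemma~\ref{lem:weights}.
\end{remark}

\begin{remark}
The argument uses the preprint \cite{BMR} only through Theorem~\ref{thm:bmr}.
It does not determine the group $\kappa_n$ or the order of $J(\xi)$.
It also says nothing about heights $n\le p-2$, since the induction starts from a
subgroup of order $p$ in $S_{p-1}$.
\end{remark}

\end{document}
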